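# Optimal Rates for Local Statistics of Dimers on Tower Graphs and General Periodic Domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how well, and on how large a window, a random dimer cover is approximated by a translation invariant Gibbs measure. At a liquid point of the square-hexagon tower of size $N$, the total variation distance on a window of size $L$ has order $\min(1,L^2/N)$. We deduce this from the same estimate for arbitrary domains in any nondegenerate periodic planar bipartite graph. The general proof uses no exact formula for the domain.

## 1. Introduction

### 1.1 Background

The rescaled height function of a random perfect matching of a large region in a periodic planar bipartite graph converges to a limit shape $h$ [CKP, She, Kuc]. The local statistics conjecture [CKP, KOS] says that near a point $x$ the matching converges to the ergodic Gibbs measure $\pi_s$ of slope $s=\nabla h(x)$.

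Nicoletti [Nic, Theorem 1.1] proved this for the tower graphs of the square-hexagon lattice, starting from a double contour integral. Exact formulas also give the result for a class of lozenge polygons [Pet], for doubly periodic Aztec diamonds [BB], and for astroidal zig-zag graphs [BBG]. For uniform lozenge tilings, after work of Kenyon [Ken] and Gorin [Gor], Aggarwal [Agg] proved it at the liquid points of general domains.

These theorems assert convergence on a fixed window. We find the exact order of the error as a function of both the domain size and the window size.

### 1.2 Main Results and Plan

Let $d_L^p(P,Q)$ be the total variation distance between the laws, under $P$ and $Q$, of the set of matched edges meeting the square of side $2L$ centered at $p$.

**Theorem 1.1.** *Let $P_N$ be the dimer measure on the tower of size $N$ with weights $\alpha,\beta>0$, as in [Nic]. Let $(x,u)$ be a liquid point, $s$ the slope of the limit shape there, and $p=(\lfloor 3Nx\rfloor,\lfloor Nu\rfloor)$. There are $c,C>0$ such that, for large $N$ and $C\le L\le cN$,*
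$$c\min(1,L^2/N)\le d^p_L(P_N,\pi_s)\le C\,L^2/N .$$

Thus the approximation holds in total variation if and only if $L=o(\sqrt N)$, and on a fixed window the error is $O(1/N)$.

This is a case of a general theorem. Let $\mathcal L$ be a connected simple $\mathbb Z^2$-periodic planar bipartite graph with arbitrary positive periodic weights. We assume that it is *nondegenerate*:

- its Newton polygon has nonempty interior;
- every edge lies in a $\mathbb Z^2$-periodic matching;
- every finite nonempty set $A$ of vertices of one color has at least $|A|+2$ neighbors.

The hexagonal, square and square-hexagon lattices are examples. Call a slope *liquid* if it is a non-integer interior point of the Newton polygon.

Let $\mathcal O\subset\mathbb R^2$ be open. Let $\Gamma_N$ be any finite weighted bipartite plane graphs which coincide with $\mathcal L$ on $N\mathcal O$, with dimer measures $P_N$. Assume that the rescaled height functions converge in probability, locally uniformly and modulo constants, to a function $h\in C^2(\mathcal O)$ with liquid slopes. By the variational principle and [DS], this covers the liquid region of a general domain.

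**Theorem 1.2.** *Let $x\in\mathcal O$ and $p=p_N\in\mathbb Z^2$ with $p/N\to x$. There are slopes $s_N\to\nabla h(x)$ and $c,C>0$ such that, for large $N$ and $1\le L\le cN$,*
$$d_L^p(P_N,\pi_{s_N})\le C\,L^2/N .$$
*If $D^2h(x)\neq0$ and $L\ge C$, then $d^p_L(P_N,\nu)\ge c\min(1,L^2/N)$ for every translation invariant measure $\nu$.*

The slope must depend on $N$ because no rate of convergence of the heights is assumed. We do not treat frozen or gaseous points, arctic curves, or the integer slopes at nodes of the spectral curve.

Section 2 bounds the growth of the inverse Kasteleyn matrix and fixes the signs of its $2\times2$ minors. Section 3 turns each column into a map without zeros and proves regularity of its logarithm. Section 4 derives the theorems.

The map in Section 3 is a t-holomorphic function in the sense of [CLR], a notion rooted in the T-graphs of [KS]. The regularity argument adapts Moser's logarithmic estimate [Mos] and improvement of flatness [Sav]; a multiscale scheme for tilings appears in [Agg]. The path switching in Section 2.2 is classical [HL], and the change of weights in Section 4.2 is in the spirit of [Dub].

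## 2. The Inverse Kasteleyn Matrix

### 2.1 Gibbs Measures and Complex Coordinate

Let $\mathbf K$ denote a real Kasteleyn matrix, with rows indexed by black vertices. For a finite graph put $K=\mathbf K^{-1}$. On a disc where the graph coincides with $\mathcal L$ we use fixed periodic signs. The edges $w_ib_i$ all occur with probability
$$\prod_i\mathbf K(b_i,w_i)\,\det K(w_i,b_j).\tag{2.1}$$
A function $f$ on white vertices is a *solution* in a region if $\mathbf Kf=0$ there.

Let $P(\zeta)=\sum_jp_j\zeta^j$, $\zeta=(z_1,z_2)$, be the determinant of $\mathbf K$ on functions with $f(w+n)=\zeta^nf(w)$. Every solution satisfies $\sum_jp_jf(w+j)=0$. We use the following facts from [KOS, KO].

- $P$ is irreducible and defines a Harnack curve.
- A liquid slope $s$ corresponds to two non-real simple zeros $\zeta,\bar\zeta$, which are the only zeros on their torus.
- Both $s$ and $\log|\zeta|=(\log|z_1|,\log|z_2|)$ are local coordinates on the curve, and $\xi=\log z_1$ is a holomorphic one.
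- The measure $\pi_\zeta=\pi_s$ is given by (2.1), with the inverse $K_\zeta$ obtained by Fourier inversion on that torus.

We always work near one such point, and may assume $z_1\notin\mathbb R$. Constants are locally uniform in $\zeta$.

Let $\varphi_\zeta(w)$ and $\varphi^*_\zeta(b)$ be the right and left null vectors of $\mathbf K$ with multipliers $\zeta$ and $\zeta^{-1}$, chosen holomorphic in $\xi$. We identify the plane with $\mathbb C$ by the real linear bijection $U(n)=\partial_\xi\log\zeta^n$, and write $U=U(w)$ and $V=U(b)$. Discs are denoted $D_r$.

The *gauge of $\zeta$* multiplies the weight of $wb$ by $e^{\log|\zeta|\cdot(w-b)}$. Estimates involving $\zeta$ are written in this gauge. With a suitable normalization of $\varphi\varphi^*$ we have [KOS, §4]
$$K_\zeta(w,b)=\frac1\pi\operatorname{Im}\frac{\varphi(w)\varphi^*(b)}{U-V}+O(|w-b|^{-2}).\tag{2.2}$$
Doing one of the two Fourier integrals by residues leaves an integral along the curve from $\bar\zeta$ to $\zeta$. Hence
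$$dK_\zeta=\operatorname{Im}(c_\zeta\,\varphi\varphi^*\,d\xi),\qquad c_\zeta\ne0.\tag{2.3}$$

### 2.2 A Growth Bound

For a finite graph $\Gamma$ and a vertex set $X$, let $Z(X)$ be the partition function of $\Gamma-X$ divided by that of $\Gamma$.

**Lemma 2.1.** *There is a real function $m$ on vertices such that $\mathrm{wt}(bw)\le e^{m(b)-m(w)}$ on edges, and*
$$|K(w,b)|\le Z(w,b)\le 2e^{m(w)-m(b)}\quad\text{for all }w,b.\tag{2.4}$$
*If $X$ has $k$ vertices of each color, then $Z(X)\le k!\,2^k\exp\sum_X\pm m$, with the sign $+$ at white vertices.*

*Proof.* The first inequality in (2.4) is Cramer's rule. Superimposing two matchings and switching along the path from $b$ gives
$$Z(w,b)Z(w',b')\le Z(w,w',b,b')+Z(w,b')Z(w',b).$$
If $bw'$ is an edge, it follows that $Z(w,b)\,\mathrm{wt}(bw')\,Z(w',b')\le2Z(w,b')$; this is trivial when $w=w'$ or $b=b'$. So every cyclic product $\prod_i\frac12Z(w_i,b_i)\mathrm{wt}(b_iw_{i+1})$ is at most $1$. This is exactly the solvability condition for the inequalities imposed on $m$.

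Switching along the path from $w\in X$ gives $Z(X)\le\sum_{b\in X}Z(w,b)Z(X\setminus\{w,b\})$. The last claim follows by induction. ∎

Call a matching *flat* on a large box of side $r$ if its height is within $\eta r$ of an affine function of liquid slope. Here $\eta$ is a small constant, locally uniform in the slope.

**Lemma 2.2.** *Suppose that $\Gamma$ coincides with $\mathcal L$ on such a box and has a matching $M$ which is flat there. In the concentric box of side $r/4$:*

*(a) any black and any white vertex are joined by an alternating path of length $O(r)$ which begins and ends in $M$;*

*(b) $Z(w,w',b,b')>0$ whenever $w\neq w'$ and $b\ne b'$.*

*Proof.* Choose a periodic fractional matching $\mathsf p$ of the given slope, with values in $[c,1-c]$. The flow $J=\mathsf p-1_M$ has zero flux through closed dual paths, and flux $O(\eta r)$ through all dual paths in the box. Also $|J|\ge c$ on every edge. Orient the edges along $J$, so that directed paths are alternating.

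(a) Let $A_n$ be the set reached from the black vertex in $n$ steps within the box. If a boundary curve of $A_n$ is closed or has length $\gtrsim r$, a fixed fraction of the edges crossing it point outward. So $|A_{n+1}|\ge|A_n|+c|A_n|^{1/2}$ until $A_n$ reaches the sides of the box, which takes $O(r)$ steps. Likewise, the set $A'$ from which the white vertex is reached in $O(r)$ steps extends to the sides. After that, as long as $A_n$ misses $A'$, a boundary curve of length $\gtrsim r$ separates them, and $|A_{n+1}|\ge|A_n|+cr$. This lasts $O(r)$ steps.

(b) Otherwise Hall's theorem gives a black set $A\not\ni b,b'$ with fewer than $|A|$ neighbors outside $\{w,w'\}$. Let $X$ be $A$ together with its neighbors. All edges leaving $X$ start at white vertices, and at most one is in $M$. So the flux through a boundary curve of length $n$ is at least $cn-1$.

A boundary curve meeting the inner box is therefore closed and crossed by $M$, and there is at most one. There is one, since $X$ contains $w$ or $w'$ but not $b$. Then $A$ has $|A|+1$ neighbors, including both $w$ and $w'$, and the curve separates $w,w'$ from $b,b'$. Inside the curve, one color class is nonempty and has at most one more neighbor than it has elements. This contradicts nondegeneracy. ∎

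Let $\zeta(x)$ correspond to $\nabla h(x)$, and let $m_N$ be given by Lemma 2.1 for $\Gamma_N$.

**Proposition 2.3.** *Modulo constants, $N^{-1}m_N(N\cdot)$ converges locally uniformly to a function $m_\infty$ with $\nabla m_\infty=\log|\zeta(x)|$.*

*Proof.* On a box of side $r=\delta N$ with $\delta$ small, the matching is flat with probability tending to one. Switching the path of Lemma 2.2(a) gives $Z(w,b)\ge e^{-Cr}$. By Lemma 2.1, $m_N$ oscillates by $O(r)$ on the inner box. Hence subsequential limits exist and are locally Lipschitz.

Let $x$ be a point of differentiability of a limit, and let $B$ be the gradient there in the gauge of $\zeta(x)$. In this gauge the surface tension $\sigma$ has a critical point at $s=\nabla h(x)$. We must show that $B=0$. Below, $N\to\infty$ and then $\delta\to0$.

The set $X$ of vertices covered by the matched edges meeting the box around $Nx$ takes $e^{O(r)}$ values. Fix a value of probability $e^{-O(r)}$ which comes from a matching within $o(r)$ of slope $s$. Define $X'\subset X$ in the same way from a typical sample of $\pi_{s'}$ and a box of side $r-O(1)$. The partition functions of these regions satisfy
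$$P_N(X)\,Z_{X'}/Z_X\le Z(X\setminus X')\le\exp\Big(O(r\log r)+\sum_{X\setminus X'}\pm m_N\Big).$$
The variational principle [CKP, She, Kuc] gives $\log Z_X=-r^2(\sigma(s)+o(1))$, and similarly for $X'$.

Let $\iota(s)$ be the mean of $\sum(w-b)$ over matched edges, per unit area. It is an invertible affine function of $s$. Dividing logarithms by $r^2$, we obtain
$$\sigma(s)-\sigma(s')\le B\cdot(\iota(s)-\iota(s'))$$
for all $s'$ near $s$. Thus $B=0$. ∎

### 2.3 Positivity

Split each black vertex of degree greater than three into trivalent pieces, joined through new white vertices of degree two. This preserves the measure. Lemma 2.2 remains true if $b,b'$ are pieces of different vertices, because the neighbor counts used in its proof persist. Indeed, for a single split, deleting a lone piece from a black set does not increase the excess of neighbors over elements. For a white set, neither does adding all new white vertices of the original black vertices it touches.

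Let a face have vertices $w_1,b_1,\dots,w_k,b_k$ in counterclockwise order. Choose signs $\epsilon_i$ with
$$\epsilon_i\epsilon_{i+1}\mathbf K(b_i,w_i)\mathbf K(b_i,w_{i+1})<0\qquad(i<k).$$
A complex function $F$ is *positive* on the face if $\epsilon_i\epsilon_j\operatorname{Im}(\overline{F(w_i)}F(w_j))>0$ for all $i<j$. By Kasteleyn's rule this does not depend on the starting vertex. If $\mathbf KF=0$ at a trivalent vertex, then $F$ cannot be positive on one adjacent face while $\bar F$ is positive on another.

**Lemma 2.4.** *Give the graph of Lemma 2.2 arbitrary positive weights, and let $b,b'$ as above share a face. On every other face of the inner box, $K(\cdot,b)+iK(\cdot,b')$ or its conjugate is positive.*

*Proof.* Deleting a vertex reverses the validity of Kasteleyn's rule at the merged face, so deleting two vertices of one face preserves the rule. By Jacobi's identity, the minor of $K$ with rows $w_i,w_j$ and columns $b,b'$ is $\pm Z(w_i,w_j,b,b')\neq0$.

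Let $i<j<l$. Let $f\ne0$ be a real combination of the two columns with $f(w_j)=0$, and suppose that $\epsilon_if(w_i)=t\,\epsilon_lf(w_l)$ with $t>0$. Insert in the face a black vertex joined to $w_i$ and $w_l$, with entries $\epsilon_i$ and $-t\epsilon_l$. Only the part of the face containing $w_j$ violates Kasteleyn's rule. After deleting $w_j,b,b'$, the rule holds again.

The resulting graph has a perfect matching by Lemma 2.2(b), yet $f$ is a null vector of its Kasteleyn matrix. This is impossible. So $\epsilon_if(w_i)$ and $\epsilon_lf(w_l)$ have opposite signs, which says that the signed minors for $(i,j)$ and $(j,l)$ have the same sign. Changing the starting vertex handles all pairs. ∎

**Lemma 2.5.** *After possibly conjugating $\zeta$, the function $\varphi_\zeta$ is positive on every face.*

*Proof.* By [KLRR, Theorem 8], the numbers $\varphi^*(b)\mathbf K(b,w)\varphi(w)$ are the edge vectors of a periodic realization of the dual graph with consistently oriented convex faces. Its black angles sum to $\pi$ at every vertex. Our splitting adds diagonals to the black faces. The black angles are the arguments of $\epsilon_{i+1}\varphi(w_{i+1})/\epsilon_i\varphi(w_i)$, so the required inequalities hold weakly, for all nearby $\zeta$. We check that they are strict.

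Suppose that $w,w'$ share a face and that $\lambda\varphi_\zeta(w)+\lambda'\varphi_\zeta(w')=0$ identically in $\zeta$, for real $(\lambda,\lambda')\neq0$. Then $(\lambda\delta_w+\lambda'\delta_{w'})\operatorname{adj}\mathbf K(\zeta)$ is divisible by $P$. So $\lambda\delta_w+\lambda'\delta_{w'}$ is a finite combination of rows of $\mathbf K$. These rows become dependent when $w,w'$ are deleted. This contradicts Lemma 2.2(b), applied in a large flat region with distant $b,b'$ sharing a face.

Thus $\varphi_\zeta(w')/\varphi_\zeta(w)$ is meromorphic, is not a real constant, and has values in a closed half-plane. By the open mapping theorem it is finite and non-real. In particular, if one value of $\varphi_\zeta$ vanished then all would. ∎

The same holds with colors exchanged. So $|\varphi|$ and $|\varphi^*|$ are of order one in the gauge of $\zeta$. By (2.3), no edge probability of $\pi_\zeta$ has a critical point in $\zeta$, so all are positive. Also, with $\beta=\xi'-\xi$,
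$$\varphi_{\zeta'}(w)=\varphi_\zeta(w)\exp\big(\beta U+O(|\beta|+|\beta|^2|w|)\big).\tag{2.5}$$

### 2.4 Linear Estimates

Let $S$ be translation by $(1,0)$. Let $\Pi=\Pi_\zeta$ be the polynomial in $S$ of degree $7$ which equals $1$ to fourth order at $z_1$ and $0$ to fourth order at $\bar z_1$. Its conjugate is $\bar\Pi=1-\Pi$.

**Lemma 2.6.** *Let $f$ be a solution in $D_r$ with $|f|\le1$ near $\partial D_r$. In $D_{0.9r}$:*

*(a) if $f$ is real, then $f=\operatorname{Im}(\varphi H(U))+O(1/r)$, with $H$ holomorphic and $O(1)$;*

*(b) the first and second $\mathbb Z^2$-differences of $\Pi f/\varphi$ are $O(r^{-1})$ and $O(r^{-2})$;*

*(c) $\Pi\bar\Pi f=O(r^{-4})$, and $(\Pi_\zeta-\Pi_{\zeta'})f=O(r^{-4})$ if $|\zeta-\zeta'|\lesssim1/r$.*

*If instead $\mathbf Kf=t\delta_b$ with $b$ at the center, then $|t|\lesssim r$, and these estimates apply to $f-tK_\zeta(\cdot,b)$.*

*Proof.* The Cauchy formula $f=K_\zeta\,\mathbf K(f1_{D_r})$ has $O(r)$ bounded sources near $\partial D_r$. So (a) follows from (2.2).

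If a Laurent polynomial vanishes to order $j$ at $\zeta$ and $\bar\zeta$, applying it to $K_\zeta$ gives the Fourier coefficients of a function with singularities of degree $j-1$. These are $O(|w-b|^{-1-j})$. This gives (b) and the first part of (c). For the second part, expand $\Pi_\zeta-\Pi_{\zeta'}$ in powers of $(S-z_1)(S-\bar z_1)$ with coefficients linear in $S$. The $j$th coefficient is $O(r^{j-4})$.

The bound on $t$ follows by pairing $\mathbf K(f1_{D_r})$ with $\varphi^*$. ∎

## 3. Regularity of the Columns

### 3.1 A Map Without Zeros

Triangulate the plane periodically, using the white vertices as vertices. The neighbors of each black vertex span a *black triangle*, and the white vertices of each face span a polygon which we cut into *face triangles*. Call the midpoints of the sides *nodes*. Joining them cuts out a *black cell* or *face cell* in each triangle, and leaves a *white cell* around each white vertex.

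For real $f$, define $\Psi=\Psi_\zeta$ at the node of $ww'$ by
$$\operatorname{Im}(\varphi(w)\Psi)=f(w),\qquad\operatorname{Im}(\varphi(w')\Psi)=f(w').$$
Lemma 2.5 makes this well defined. Extend $\Psi$ piecewise linearly, after triangulating the white cells. It is constant on a black cell where $\mathbf Kf=0$. It maps a white cell to a segment, which is covered by the images of the sides of that cell.

**Lemma 3.1.** *On a face cell, $\Psi$ is either constant or an orientation preserving map onto a triangle with angles bounded below. If $f=K(\cdot,b)$ in the inner box of Lemma 2.2, then $\Psi$ has no zero outside the cell of $b$, and has winding number $-1$ around that cell.*

*Proof.* For a counterclockwise triangle $w_1w_2w_3$ put $n_1=\operatorname{Im}(\overline{\varphi(w_2)}\varphi(w_3))$, and cyclically. Then $\sum n_i\varphi(w_i)=0$. The image of the cell is bounded by the lines $\operatorname{Im}(\varphi(w_i)\,\cdot)=f(w_i)$. Up to a universal sign, its signed area is
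$$\Big(\sum n_if(w_i)\Big)^2\Big/\,2n_1n_2n_3 ,$$
and the origin has barycentric coordinates proportional to $n_if(w_i)$.

By Lemma 2.5, $n_1n_2n_3$ is negative for face triangles and positive for black ones. So all face cells are mapped with the same orientation, for every $f$. It is the orientation of the $U$-plane, because the solution $\operatorname{Im}\partial_\xi\varphi$ has $\Psi=U+O(1)$.

Now let $f=K(\cdot,b)$ and fix a face triangle. Apply Lemma 2.4 with a vertex $b'$ which shares a different face with $b$. It gives a relation $\sum n_i'f(w_i)=0$ with $n_i'n_i>0$, and shows that no two of the $f(w_i)$ vanish. So the numbers $n_if(w_i)$ take both signs, and the image avoids $0$. There is also no zero at a node, and hence none on the other black cells.

For the triangle of $b$, the numbers $n_if(w_i)$ are proportional to the edge probabilities $\mathbf K(b,w_i)f(w_i)$, which are positive by Lemma 2.2(a). So its image surrounds $0$, with reversed orientation. White cells add no further points to the image. ∎

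The proof allows the weights to be changed outside the region under study. We call such a column $f$ *admissible* in the region, and call $b$ its *pole* if it lies in the region. Put
$$\mu=\mu_\zeta=\log|\Psi|\ \text{ without a pole},\qquad \mu=\log\big|\pi(U-V)\Psi/\varphi^*(b)\big|\ \text{ with a pole}.$$
In Lemma 2.6(a) we have $\Psi=H+O(1/r)$. That lemma therefore gives two facts about a disc with no pole or with the pole at its center.

- An upper bound for $\mu$ on the outer half of the disc extends inside, up to an additive constant.
- With a pole, $\mu\ge-C$ at some node near every circle about the center.

### 3.2 Harnack Inequality and Harmonic Approximation

For a face cell $T$, let $s_T$ be the diameter of $\Psi(T)$ and $d_T$ its distance from $0$. Put $\ell_T=\log(1+s_T/d_T)$. Then $\log\Psi$ oscillates by $O(\ell_T)$ on $T$.

**Lemma 3.2.** *Let $f$ be admissible without a pole in $D_{4r}$, with $r$ large. Suppose that $u=\mathrm{const}-\log|\Psi|\ge1$ there. Then, for some $c_0,\gamma_0>0$:*

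*(a) $\sum_{T\subset D_{3r}}\min(\ell_T,\ell_T^2)\lesssim\max_{D_{3r}}u^2$;*

*(b) if $\min_{D_r}u\le c_0r$, then $\max_{D_r}u\lesssim\min_{D_r}u$;*

*(c) if $\operatorname{osc}_{D_{4r}}u\le\omega$ with $\omega\ge1$, then $\operatorname{osc}_{D_s}u\lesssim\omega(s/r)^{\gamma_0}$ for $C\omega\le s\le r$.*

*Proof.* Let $\vartheta=\arg\Psi$, and let $I_T=\int_{\Psi(T)}(u|z|)^{-2}dA(z)$, regarding $u$ as a function of $t=\log|z|$. Since the angles of $\Psi(T)$ are bounded below and $u\ge1$,
$$I_T\asymp\min(1,s_T/d_T)\int_{\log d_T}^{\log(d_T+s_T)}u^{-2}\,dt .$$
Treating $s_T\le d_T$ and $s_T>d_T$ separately, we get
$$\int_T\frac{|\nabla\vartheta|}u+\int_{\partial T}\frac{|d\vartheta|}u\lesssim\min(1,\sqrt{I_T}),\qquad
\int_{\partial T}|d\log\min(u,r)|\lesssim\sqrt{I_T}+rI_T .\tag{3.1}$$
On a white cell the Jacobian vanishes, and $\int|\nabla\vartheta|/u$ is bounded by the integrals over its sides.

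Apply Stokes' theorem to $\chi^2d\vartheta/u$, for a cutoff $\chi$ with $|\nabla\chi|\lesssim1/r$. The Jacobian is nonnegative, so with $\chi_T=\min_T\chi$,
$$\sum\chi_T^2I_T\lesssim r^{-1}\sum\chi_T\sqrt{I_T}+1 .$$
Hence $\sum_{T\subset D_{3r}}I_T\lesssim1$, which gives (a).

Next, inside a simple closed curve made of sides of cells, $u$ stays within its range on the curve. To see this, apply Stokes' theorem to $\psi(u)\,d\vartheta$, with $\psi$ zero on that range and strictly increasing outside it. It follows that $\Psi$ is constant on every face cell on which $u$ leaves the range. This property spreads through shared nodes to the neighboring black and face cells, until it reaches the curve, a contradiction.

There are $\gtrsim r$ disjoint such curves surrounding $D_r$ in $D_{2r}$. By (3.1), $\log\min(u,r)$ has bounded variation on one of them. This proves (b).

For (c), apply (b) on shrinking discs to $\max\log|\Psi|+1-\log|\Psi|$. The oscillation decays geometrically until it is $O(1)$. From that scale on, Lemma 2.6(a) gives linear decay. ∎

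**Lemma 3.3.** *There is $\gamma\in(0,\frac12)$ with the following property. Fix bounded domains $\mathcal D'\Subset\mathcal D$ and a small $\theta>0$. Let $f$ be admissible in $r\mathcal D$, with its pole, if any, in $r\mathcal D'$. Let $\mathcal E$ be $r\mathcal D'$ minus the disc of radius $\theta r$ about the pole.*

*Suppose that $\mu\le\kappa+\omega$ at all nodes and $\mu\ge\kappa-\omega$ at some node of $\mathcal E$, where $\omega\ge1$ and $\delta=\omega/r$ is sufficiently small. Then there is a harmonic function $g$ on $r\mathcal D'$ such that, on $\mathcal E$,*
$$|\mu-\kappa|\lesssim\omega,\qquad|\mu-g|\lesssim\omega\delta^\gamma .$$

*Proof.* We work on a domain between $\mathcal D'$ and $\mathcal D$. Let $\eta=\delta^c$ with $c$ small, and remove the disc of radius $\eta r$ about the pole. Chaining Lemma 3.2(b) gives $|\mu-\kappa|\lesssim\omega$ on $\mathcal E$, and $|\mu-\kappa|\lesssim\omega\eta^{-C}$ on the whole remaining region. By Lemma 3.2(a),
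$$\sum\min(\ell_T,\ell_T^2)\lesssim\omega^2\eta^{-C},\qquad\sum\ell_T\lesssim r\omega\eta^{-C}.$$

Identify one orbit of white vertices with $\mathbb Z^2$. Let $\ell(n)$ be the largest $\ell_T$ within a fixed distance of $n$, and put
$$\tilde\Psi=\frac{(S-\bar z_1)f}{\varphi\operatorname{Im}z_1}.$$
Then $\sum_jp_j\zeta^j\tilde\Psi(n+j)=0$. Where $\ell(n)$ is small, $\tilde\Psi=\Psi(1+O(\ell))$. Let $\Lambda=\log\tilde\Psi$ at these points and $\Lambda=\log\Psi$ at the others, following a local branch of $\log\Psi$. Since $\sum p_j\zeta^j=0$, in both cases
$$\sum_jp_j\zeta^j\Lambda(n+j)=O\big(\min(\ell(n),\ell(n)^2)\big).$$
To first order this difference operator is a nonzero multiple of $\bar\partial$, because $\sum p_j\zeta^jU(j)=0$ and $dP\neq0$.

Mollify $\Lambda$ at scale $s=\delta^{1/10}r$. Summation by parts gives
$$|\bar\partial\Lambda_s|\lesssim\eta^{-C}(\omega^2s^{-2}+r\omega s^{-3})\lesssim\eta^{-C}\delta^{1.7}.$$
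By Lemma 3.2(c), $\operatorname{Re}\Lambda_s-\log|\Psi|=O(\omega\eta^{-C}\delta^{\gamma_0/10})$. Subtract the Cauchy transform of $\bar\partial\Lambda_s$, and add $\log(\pi(U-V)/\varphi^*(b))$ if there is a pole. For small $c$ we obtain a locally holomorphic function whose real part is $\mu+O(\omega\delta^\gamma)$.

By Lemma 3.1 this function is single valued around the pole. Its real part is at most $\kappa+C\omega$, and has a constant mean $\kappa+O(\omega)$ on circles about the pole. So the coefficient of $(U-V)^{-n}$ in its Laurent series is $O(\omega(C\eta r)^n)$. Discarding these terms costs $O(\omega\eta)$ on $\mathcal E$ and produces $g$. ∎

### 3.3 Second Order Expansion

**Proposition 3.4.** *There are $\omega_0,\varepsilon_0>0$ with the following property. Let $f$ be admissible in $D_R$, with no pole or with a pole at the center $0$. Suppose that $\mu_\zeta\le\kappa+\omega$ at all nodes and $\mu_\zeta\ge\kappa-\omega$ at some node of $D_{R/2}\setminus D_{R/4}$, where $\omega_0\le\omega\le\varepsilon_0R$. Put $r_0=R/\sqrt\omega$.*

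*Then there are $\zeta',a,\kappa'$ with $|\zeta'-\zeta|\lesssim\omega/R$ and $|a|\lesssim\omega/R^2$ such that, in the coordinate of $\zeta'$,*
$$\mu_{\zeta'}=\kappa'+\operatorname{Re}aU^2+O\big(\omega(|U|/R)^{2+\gamma}\big),\qquad r_0\le|U|\le R/4.\tag{3.2}$$
*If there is a pole, then $\kappa'=O(\omega^{-\gamma/2})$. Moreover, for fixed $A$, large $\omega$ and $|U|\le Ar_0$,*
$$f=K_{\zeta'}(\cdot,b)+\frac1\pi\operatorname{Im}\Big(\varphi_{\zeta'}\varphi^*_{\zeta'}(b)\frac{e^{aU^2}-1}U\Big)+O(\omega^{-\gamma/2}/r_0).\tag{3.3}$$

*Proof.* Let $R_j=\theta^jR/2$ and $E_j=C\omega(R_j/R)^{2+\gamma}$. We construct $\zeta_j,\kappa_j$ and $a_j=O(\omega/R^2)$ with
$$|\mu_{\zeta_j}-\kappa_j-\operatorname{Re}a_jU^2|\le E_j$$
at the nodes with $R_j/2\le|U|\le R_j$. Lemma 3.3 gives this for $j=0$, with $a_0=0$.

Suppose that it holds for $j$ and that $R_j\ge r_0$. Then Lemma 3.3 applies in $D_{R_j}$ with parameter $\omega_j\asymp\omega R_j^2/R^2$. Its error is at most $C_\theta\varepsilon_0^\gamma E_j$. The harmonic function $g-\kappa_j-\operatorname{Re}a_jU^2$ is $O(E_j)$. So for $|U|\asymp\theta R_j$ it equals
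$$\operatorname{Re}(\kappa''+\beta U+a''U^2)+O(\theta^3E_j),\qquad|\kappa''|+|\beta|R_j+|a''|R_j^2\lesssim E_j .$$

Set $\xi_{j+1}=\xi_j+\beta$, $a_{j+1}=a_j+a''$ and $\kappa_{j+1}=\kappa_j+\kappa''$. By (2.5), the change of $\zeta$ removes the linear term. Together with the change of coordinate it costs
$$O(|\beta|+|\beta|^2R_j+|\beta|\omega R_j^2/R^2)=O(\varepsilon_0E_j).$$
Choosing first $\theta$ and then $\varepsilon_0$ small completes the induction. The increments are geometrically summable, and the last values give (3.2).

Suppose that there is a pole. By Lemma 2.6, on a circle $|U|\asymp r_0$ we have
$$\pi U\Psi_{\zeta'}/\varphi^*_{\zeta'}(b)=1+UH(U)+O(e^{\kappa'}/r_0),$$
where $H$ is holomorphic inside and comes from the solution $f-K_{\zeta'}(\cdot,b)$. By (3.2) and Lemma 3.1, the function $(1+UH)e^{-aU^2-\kappa'}$ has modulus $1+O(\omega^{-\gamma/2})$ and winding number zero on the circle. So it has no zeros inside, and it is constant up to $O(\omega^{-\gamma/2})$ on a smaller disc. Evaluating at $0$ gives both remaining claims. ∎

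## 4. Local Statistics

### 4.1 Asymptotics of the Kernel

From now on $\gamma>0$ may decrease.

**Theorem 4.1.** *For large $N$ and $|p-Nx|\le cN$ there are $\zeta=\zeta_p$ and $a=a_p=O(1/N)$ with the following property. Take the origin at $p$. For $1\le L\le c\sqrt N$ and $w,b\in D_L$,*
$$K(w,b)=K_\zeta(w,b)+\frac1\pi\operatorname{Im}\Big(\varphi(w)\varphi^*(b)\frac{e^{a(U^2-V^2)}-1}{U-V}\Big)+O\Big(\frac1N+\frac L{N^{1+\gamma}}\Big).\tag{4.1}$$
*If $p/N\to x$, then $\zeta_p\to\zeta(x)$ and $\liminf N|a_p|\gtrsim|D^2h(x)|$.*

*Proof.* **Step 1: One variable at a time.** Fix a small $\varepsilon>0$. By Proposition 2.3 there is $R\asymp N$ such that, in the gauge of $\zeta(x)$, the function $m=m_N$ oscillates by at most $\varepsilon R/2$ within distance $4R$ of $Nx$. By (2.4), Proposition 3.4 applies to every nearby column $K(\cdot,b)$, with $\omega=\varepsilon R$ and $r_0\asymp\sqrt N$. Call the resulting parameters $\zeta_b,a_b$.

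By (3.3), edge probabilities are bounded below. So Lemma 2.1 shows that $m$ is Lipschitz.

**Step 2: Dependence on $b$.** Combine (2.4) with (3.2), and with the version of (3.2) for rows, taking the pole at a neighbor of $b$. For $r=|w-b|$ between $Cr_0$ and $cR$ we obtain
$$\log|\zeta_b|\cdot(w-b)+\operatorname{Re}a_b(U-V)^2-E\le m(w)-m(b)\le\log|\zeta^*_b|\cdot(w-b)+\operatorname{Re}a^*_b(U-V)^2+E.\tag{4.2}$$
Here $E=C\log N+CN(r/N)^{2+\gamma}$, each side uses its own coordinate, and $a_b^*=O(1/N)$.

Let $\zeta,a$ be the parameters of a black vertex next to $p$, and take the origin there. Put $r_1=N^{1/2+\gamma/6}$, so that $E=O(\log N)$ for $r\asymp r_1$. For $|b|\le20r_0$, the linear terms in (4.2) show that $\zeta_b$ and $\zeta_b^*$ are within $O(r_1/N)$ of $\zeta$.

We may therefore pass to the gauge and coordinate of $\zeta$, at a cost $O(r_1^3/N^2)$. The two bounds become $\operatorname{Re}Q_b$ and $\operatorname{Re}Q_b^*$, where
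$$Q_b=(\xi_b-\xi)(U-V)+a_b(U-V)^2$$
and $Q_b^*$ is defined similarly. On circles about $V$ of radius $\asymp r_1$, the function $\operatorname{Re}(Q_b^*-Q_b)$ has mean zero and is at least $-C\log N$. So it is $O(\log N)$.

Thus $m-\operatorname{Re}Q_b$ is constant up to $O(\log N)$ at this scale, for every $b$. Comparing different $b$ gives $a_b^*=a+o(1/N)$ and
$$Q_b=a(U^2-V^2)+O\big((r_0/r_1)\log N\big)\qquad(|U|\lesssim r_0).$$
Insert this in (3.3) on a circle of radius $Cr_0$, and extend inward by Lemma 2.6(a) and the maximum principle. We conclude that
$$\text{(4.1) holds on }D_{20r_0}\text{ with error }O(N^{-1/2-\gamma}).\tag{4.3}$$

Now take $r=tN$ in (4.2), let $N\to\infty$, and then let $t\to0$. Comparison with the Taylor expansion of $m_\infty$ at $x$ proves the last sentence of the theorem.

**Step 3: The mixed term.** The difference $\Delta=K-K_\zeta$ is a solution in each variable and is $O(1/r_0)$. The Cauchy formula in both variables gives, on $D_{r_0}$,
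$$\Delta=\operatorname{Im}\big(\varphi\varphi^*H_1(U,V)+\varphi\overline{\varphi^*}H_2(U,\bar V)\big)+O(1/N),\tag{4.4}$$
with $H_1,H_2$ holomorphic and $O(1/r_0)$. We claim that $H_2=O(1/N)$ on $D_{r_0/2}$. The proof is a discrete Schwarz lemma.

Fix $b_0\in D_{r_0/2}$, move the origin there, and identify an orbit of white vertices with $\mathbb Z^2$. Let $4r_0\le|n|\le R/8$, and let $b$ be within a fixed distance of $b_0$. By (3.2), $\log|\Psi_{\zeta_b}|$ oscillates by $O(\omega|n|^2/R^2)$ on the disc of radius $|n|/2$ about $n$. Apply Proposition 3.4 again in this disc, and then Lemma 3.2. We obtain $\zeta_{n,b}=\zeta+O(\varepsilon)$ such that $|\Psi_{\zeta_{n,b}}|$ varies by a bounded factor within distance $cr_0$ of $n$. By Lemma 2.6(a), its argument also varies by $O(1)$.

If $b,b'$ share a face, Lemma 2.4 confines the ratio of their maps $\Psi$ to a half-plane. By (2.5), this forces $|\zeta_{n,b}-\zeta_{n,b'}|\lesssim1/r_0$. So a single point $\zeta_n$ serves for all these $b$. Put $\zeta_n=\zeta$ for $|n|<4r_0$. Comparing overlapping discs gives
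$$|\zeta_n-\zeta_{n'}|\lesssim r_0^{-1}+|n-n'|/N .\tag{4.5}$$

The same reasoning applies to rows. Hence, for $|n|\ge4r_0$, on a fixed neighborhood of $(n,b_0)$,
$$K=\operatorname{Im}(c_1\varphi\varphi^*+c_2\varphi\overline{\varphi^*})+O\big(\varepsilon(|c_1|+|c_2|)\big).$$
For two white and two black vertices sharing faces, the minor of the main term is a nonzero periodic multiple of $|c_1|^2-|c_2|^2$. By Lemma 2.4, the sign of the true minor does not depend on $n$. By (4.3), it is the sign obtained when $c_2=0$. So $|c_2|\le2|c_1|$ if $\varepsilon$ is small.

Let $f$ be obtained from $K(\cdot,b_0)$ by applying $\Pi$ in the second variable, with $S$ replaced by $S^{-1}$. Put
$$F_+(n)=(\Pi_{\zeta_n}f)(n),\qquad F_-(n)=(\Pi_{\zeta_n}\bar f)(n),\qquad\rho=F_-/F_+ .$$
Fix a small $\eta>0$, and consider $\eta r_0\le|n|\le R/8$. Put $s_n=\min(|n|,r_0)$. The bound on $c_2$, and (4.3) when $|n|<4r_0$, show that $|f/\varphi_{\zeta_n}|\lesssim|F_+(n)/\varphi_{\zeta_n}(n)|$ within distance $cs_n$ of $n$. In particular $|\rho|\lesssim1$.

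By Lemma 2.6(c), near each point $F_\pm$ agree with exact solutions up to $O(r_0^{-4}|F_+|)$. Put $k_j(n)=p_jF_+(n+j)/F_+(n)$. Using also Lemma 2.6(b), we get
$$\sum_jk_j(n)\rho(n+j)=O(r_0^{-4}),\quad\sum_jk_j=O(r_0^{-4}),\quad k_j=p_j\zeta_n^j+O(s_n^{-1}),\quad\nabla k_j=O(s_n^{-2}).\tag{4.6}$$

Define
$$G=\frac1N+\max_{r_0\le|n|\le R/8}\frac{|\rho(n)|}{|n|}.$$
For $\eta r_0\le|n|<4r_0$ we have $|F_+|\asymp1/|n|$, and $K_\zeta$ contributes only $O(|n|^{-5})$ to $F_-$. The contribution $F_-^\Delta$ of $\Delta$ is a solution without a pole. It is $O(G)$ for $r_0\le|n|\le2r_0$, and hence also inside. In particular $|\rho(n)|\lesssim G|n|$ for all $|n|\ge\eta r_0$.

Fix $q$ with $r_0\le|q|\le\eta R/2$, and use the coordinate of $\zeta_q$. Sum the first equation of (4.6) against
$$g=\frac{\chi}{U\,(U-U(q))}.$$
Here the smooth cutoff $\chi$ removes a disc of radius $\asymp\eta r_0$ about $0$, a disc of radius $\asymp N^{1/4}$ about $q$, and the exterior of a disc of radius $\asymp\eta R$. Summation by parts, (4.5) and (4.6) give
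$$\Big|\sum\rho\,\bar\partial g\Big|\lesssim o(G)+\sum_nG|n|\Big[\Big(\frac{|n-q|}N+\frac1{s_n}\Big)|\nabla g|+\frac{|g|}{s_n^2}+|\nabla^2g|\Big]\lesssim(\eta+o(1))G .$$
The last step uses $|\nabla^jg|\lesssim|n|^{-1}|n-q|^{-1}\min(|n|,|n-q|)^{-j}$.

The sum on the left lives on three annuli. The one about $0$ contributes $O(\eta G)$, and the outer one contributes $O(1/(\eta N))$. On the third, $\rho=\rho(q)+o(G|q|)$, by Lemma 2.6(b),(c) applied to the solution $\Pi_{\zeta_q}\bar f$. So it contributes a nonzero constant times $\rho(q)/U(q)$, up to $o(G)$.

For $|q|>\eta R/2$ we simply use $|\rho|\lesssim1$. Altogether $G\lesssim1/(\eta N)+(\eta+o(1))G$, and small $\eta$ gives $G\lesssim1/N$. By (4.4), $2iF_-^\Delta=\varphi\overline{\varphi^*}H_2+O(1/N)$. This proves the claim.

**Step 4: Choice of slope.** By (4.3) and (4.4), the holomorphic function
$$H_1-\frac{e^{a(U^2-V^2)}-1}{\pi(U-V)}$$
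is $O(N^{-1/2-\gamma})$ on $D_{r_0/2}\times D_{r_0/2}$. On $D_L\times D_L$ it therefore equals its value at $(0,0)$, up to $O(LN^{-1-\gamma})$. By (2.3), moving $\zeta$ by $O(N^{-1/2-\gamma})$ absorbs this value, within the stated error. ∎

### 4.2 The Upper Bound

Fix an orbit of edges $q=w_qb_q$, and put $\mathcal K(q,q')=\mathbf K(b_q,w_q)K(w_q,b_{q'})$.

**Lemma 4.2.** *Suppose that $K=K_\zeta+O(1/L)$ on a disc of radius $O(L)$. Let $\psi$ be supported there, with $|\psi|+L|\nabla\psi|\lesssim\eta/L$ and $\eta$ small. Then $\|\mathcal K\psi\|_{\ell^\infty\to\ell^\infty}\lesssim\eta$, and*
$$\log\mathbb E\prod_{q\in M}(1+\psi_q)=\sum_q\psi_q\,\mathbb P(q\in M)+O(\eta^2).$$

*Proof.* The expectation is $\det(1+\mathcal K\psi)$. The estimate $|\mathcal K(q,q')|\lesssim(1+|q-q'|)^{-1}$ gives the norm bound, and gives $|\operatorname{tr}(\mathcal K\psi)^j|\le(C\eta)^j$ for $j\ge3$.

For $j=2$ use (2.2). Up to terms contributing $O(\eta^2)$, the product $\mathcal K(q,q')\mathcal K(q',q)$ is a combination of $U(q-q')^{-2}$, $(\zeta/\bar\zeta)^{q-q'}|U(q-q')|^{-2}$ and their conjugates. Summed against $\psi_{q'}$, each is $O(\eta/L)$. This follows from angular cancellation for the first and from summation by parts for the second. ∎

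We may assume that $L$ is large and that $\eta=L^2/N$ is small. Since constants do not matter, we take $D_L$ as the window. Let $C_1$ be a large constant, chosen below, and put
$$L'=C_1^2L,\qquad\tau=N^{-1}+LN^{-1-\gamma}.$$
We first cancel the middle term of (4.1).

**Lemma 4.3.** *The weights of $\Gamma_N$ can be changed outside $D_{2L'}$ so that the new measure $\tilde P$ is within $O(\eta)$ of $P_N$ in total variation, and its kernel satisfies $\tilde K=K_\zeta+O(\tau)$ on $D_{L'}$.*

*Proof.* Multiply the weight of $q$ by $1+\psi(U(q))$. Here $\psi=\operatorname{Re}(t\,e^{3i\arg U})\chi(|U|/L')$, and $\chi$ is a bump function on $[2,3]$. Let $\lambda$ be the area of a fundamental domain in the $U$-plane, and put $\kappa=\varphi^*(b_q)\mathbf K(b_q,w_q)\varphi(w_q)\ne0$. Let $B$ be the Cauchy transform solving $\bar\partial B=i\kappa\psi/(2\lambda)$.

On $D_{2L'}$ the function $B$ is a multiple of $U^2$. Choose $t=O(\eta/L)$ so that $A=aU^2+B$ vanishes there. Lemma 4.2, applied to $\psi$ and to $2\psi+\psi^2$, gives $\mathbb E(d\tilde P/dP_N)^2=1+O(\eta^2)$. This proves the first claim.

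For $b\in D_{L'}$, the new column solves
$$\tilde K(w,b)+\sum_qK(w,b_q)\,\psi_q\,\mathbf K(b_q,w_q)\,\tilde K(w_q,b)=K(w,b).$$
Substitute the trial function
$$K_\zeta+\frac1\pi\operatorname{Im}\Big(\varphi\varphi^*\frac{e^{A(U)-A(V)}-1}{U-V}\Big),$$
and use (2.2) and (4.1). The terms carrying the factors $(\zeta/\bar\zeta)^{\pm q}$ are summed by parts. The others are Riemann sums, and their main parts cancel by the Cauchy–Pompeiu identity
$$\frac{e^{B(U)-B(V)}-1}{U-V}=\frac1\pi\int\frac{\bar\partial B(Q)\,e^{B(Q)-B(V)}}{(U-Q)(Q-V)}\,d^2Q .$$

For $w\in D_{L'}$ all summands are smooth at scale $L$, and the residual is $O(\tau+\eta/L^2)=O(\tau)$. For $w$ in the support of $\psi$, the singularity at $Q=U$ raises this to $O(\tau+N^{-1}\log L)$. The sum over $q$ is an operator of norm $O(\eta)$. So the Neumann series bounds the error on $D_{L'}$ by $O(\tau+\eta N^{-1}\log L)=O(\tau)$. ∎

*Proof of the upper bound in Theorem 1.2.* It remains to compare $\tilde P$ with $\pi_\zeta$. Let $P_1$ be either of them and $P_2$ the other, with kernels $K_1,K_2$. By the Cauchy formula, $K_2=K_1+K_1YK_1$ on the window. The matrix $Y(b,w)$ is $O(\tau)$, and is supported on $b$ near $\partial D_{C_1L}$ and $w$ near $\partial D_{2C_1L}$.

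Let $E$ be the set of matched edges meeting the window. Let $K_1^E$ be the Schur complement of the block of $K_1$ indexed by the vertices of $E$. For $\tilde P$, this is the inverse Kasteleyn matrix of the graph with those vertices removed. By (2.1),
$$P_2(E)/P_1(E)=\det(1+YT_E),\qquad T_E=K_1-K_1^E .$$
We have $|\operatorname{tr}(YT_E)^j|\le(C\tau\sum_{w,b}|T_E(w,b)|)^j$, with the sum over the $O(L^2)$ pairs above. The total variation distance is $\mathbb E_1(1-P_2/P_1)_+$. Hence
$$d_L(\tilde P,\pi_\zeta)\lesssim\mathbb E_1\min\Big(1,\ \tau\sum_{w,b}|T_E(w,b)|\Big).\tag{4.7}$$
In a finite graph, Jacobi's identity gives
$$\mathbb E|K^E(w,b)|\le\sum_E\mathrm{wt}(E)\,\big|\det K[E\cup w,E\cup b]\big|\le Z(w,b).\tag{4.8}$$

**Case 1: $L\le N^\gamma$.** Take $P_1=\pi_\zeta$. We claim that the middle expression of (4.8), formed from $K_\zeta$, is $O(1)$.

Fix $L,w,b$, and cut regions of size $N'\to\infty$ from a typical sample of $\pi_\zeta$. Their limit shape is affine. By Theorem 4.1, the expression for $K_\zeta$ is the limit of the same expression in these regions, uniformly over translates near the center.

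In the gauge of $\zeta$, their functions $m$ are uniformly Lipschitz by Step 1 above, and oscillate by $o(N')$ by Proposition 2.3. Choose $n\in\mathbb Z^2$ with $w-b=n+O(1)$. By telescoping, the average of $m(w+jn)-m(b+jn)$ over $0\le j\le cN'/|n|$ is $O(1)$. So (2.4) bounds $Z$ by a constant for some translate, which proves the claim.

Now (4.7) is $O(\tau L^2)=O(L^2/N)$.

**Case 2: $L>N^\gamma$.** Take $P_1=\tilde P$. By Lemma 4.3 and (2.2), edge probabilities in $D_{L'}$ are bounded below, and $|\tilde K|\gtrsim1/L'$ near any pair of points there. So the function $m$ of the modified graph oscillates by $O(\log L')$ on $D_{L'}$.

By (4.8) and Markov's inequality, outside an event of probability $L^{-1/\gamma}\le1/N$, all entries of $\tilde K^E$ in $D_{L'}\setminus D_{2L}$ are at most $L^{C_0}$. The exponent $C_0$ does not depend on $C_1$ once $L$ is large.

Fix such an $E$, and fix $b$ near $\partial D_R$, where now $R=C_1L$. The column $\tilde K^E(\cdot,b)$ is a limit of admissible columns, obtained by sending the weights of the edges of $E$ to infinity. So Section 3 applies to it, with $\mu\le\omega:=2(C_0+1)\log L$.

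Let $\theta=1/\log C_1$. Proposition 3.4 at the pole and (2.5) give $|\mu|\lesssim\theta\omega+1$ on the circle $|U-V|=\theta R$. Outside that circle, Lemma 3.3 gives $\mu=g+o(1)$, with $g$ harmonic on $4L<|U|<L'/2$. The function $\omega+1-g$ is positive and harmonic on this annulus, whose modulus is of order $\log C_1$. By Harnack's inequality, its logarithm varies by $O(\theta)$ on $R/2\le|U|\le3R$.

Thus $\mu\le\gamma\log L$ near $\partial D_{2R}$ if $C_1$ is large. So $|T_E(w,b)|\lesssim L^{\gamma-1}$, and (4.7) is
$$O(N^{-1}+\tau L^{1+\gamma})=O(L^2/N).\qquad∎$$

### 4.3 The Lower Bound

**Lemma 4.4.** *If $L$ is large and $L|\zeta-\zeta'|\le1$, then $d_L(\pi_\zeta,\pi_{\zeta'})\gtrsim L|\zeta-\zeta'|$.*

*Proof.* The slope is an affine function of the edge probabilities. So some orbit satisfies $|\pi_\zeta(q)-\pi_{\zeta'}(q)|\gtrsim|\zeta-\zeta'|$. Put $\psi_q=e^{i\eta\chi(q/L)/L}-1$, where $\chi\ge0$ is a bump function and $\eta$ is a small constant.

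Then $\Phi(\zeta)=\det(1+\mathcal K_\zeta\psi)$ is the expectation of a function of the window of modulus one. Lemma 4.2 gives $|\Phi|\asymp1$. By (2.3) the entries of $d\mathcal K_\zeta$ are $O(|d\xi|)$, so
$$d\log\Phi=d\pi_\zeta(q)\sum\psi+O(\eta^2L|d\xi|).$$
Since $|\sum\psi|\asymp\eta L$, integration from $\zeta$ to $\zeta'$ gives $|\Phi(\zeta)-\Phi(\zeta')|\gtrsim L|\zeta-\zeta'|$. ∎

*Proof of the lower bound in Theorem 1.2.* By monotonicity in $L$, assume $L\le c\sqrt N$. Choose $p'\in\mathbb Z^2$ at distance about $L/2$ from $p$. On the edges near $p'$, the fraction in (4.1) is $2aU(p')+O(1/N)$, and $|a|\asymp1/N$. Computing the edge probabilities there from both expansions and using (2.3), we get $|\zeta_{p'}-\zeta_p|\asymp L/N$ for large $L$.

Apply the upper bound on the windows of size $\theta L$ at $p$ and at $p'$. A translation invariant $\nu$ has the same law on both. So Lemma 4.4 gives
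$$2\,d_L^p(P_N,\nu)\ge c\,\theta L^2/N-C\theta^2L^2/N .$$
Take $\theta$ small. ∎

### 4.4 Tower Graphs

*Proof of Theorem 1.1.* We use the coordinates $(X,U)$ of [Nic]. The characteristic polynomial is
$$(1-\alpha z^{-1})(1-z^{-1})-w(z^{-1}+\beta).$$
Its Newton polygon has interior but no interior integer point, and every edge occurs in a term of this determinant.

Given a finite black set, send $\mathbf b(X,U)$ to its neighbor $\mathbf w(X-1,U)$. This injection misses two neighbors of the top vertex in the rightmost column: the upper left one and a right one. White sets are handled symmetrically. So the lattice is nondegenerate, and Theorem 1.2 applies in the liquid region.

The complex coordinate $z_0$ is a simple critical point of the action $S$ of [Nic], and $\partial_uz_0=1/(z_0S''(z_0))\ne0$. Thus $D^2h\ne0$, which gives the lower bound.

It remains to replace $s_N$ by $s$. The contour deformation in the proof of the bulk limit in [Nic, §3.2] writes $K-K^{z_0}$, at bounded distance from $p$, as
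$$\iint e^{N(S(z)-S(w))}\,g_N(z,w)\,\frac{dz\,dw}{z-w}.$$
The contours descend from $z_0$ and $\bar z_0$, and $g_N$ is uniformly bounded and analytic near these points.

Near $(z_0,z_0)$, rescale both variables by $N^{-1/2}$. The term of order $N^{-1/2}$ is odd under simultaneous reflection, so it integrates to zero and leaves $O(1/N)$. The same holds near $(\bar z_0,\bar z_0)$. The two mixed pairs have no singularity and contribute $O(1/N)$.

So the edge probabilities at $p$ are those of $\pi_s$ up to $O(1/N)$, and hence $s_N=s+O(1/N)$. By (2.3), formula (4.1) then also holds with the point $\zeta$ of slope $s$. Section 4.2 gives the upper bound. ∎
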